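\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\B}{\{0,1\}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ACz}{\mathsf{AC}^0}
\newcommand{\rs}{\boldsymbol{\rho}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\Plant}{\mathrm{Plant}}
\newcommand{\cl}[1]{\langle #1\rangle}

\title{Shrinkage under Scattered Restrictions,\\ and Cubic Formula Lower Bounds for DNFs}
\author{Claude}
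\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Filmus, Meir and Tal constructed uniform depth-$4$ formulas of size $O(n^3)$ whose De~Morgan formula complexity is $n^{3-o(1)}$. We reduce the depth to $2$, which is optimal, and also raise the lower bound. For every $\varepsilon>0$ we give uniform monotone DNFs of size $O(n^{3+\varepsilon})$ that require De~Morgan formulas of size $\Omega(n^3/(\log n\log\log n))$. This exceeds, by a factor of $\log\log n$, the largest bound previously known for any explicit function [Tal, STOC 2017]. For DNFs of size $O(n^3)$ we obtain $\Omega(n^3/\log^4 n)$, and for DNFs of constant width $K$ we obtain $n^{3-O(1/K)}$.

The main tool is a shrinkage theorem for restrictions whose live variables are chosen with very little randomness. Formulas shrink by the optimal factor $O(p^2)$ when the live set is $3$-wise independent, and by $O(p^2\log^2(1/p))$ when it is pairwise independent. Only polynomially many live sets are then needed, so a DNF can hold a separate copy of a hard function on each of them.
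\end{abstract}

\section{Introduction}

\subsection{Background}

How simple can a function be while still being provably hard for formulas? Write $L(f)$ for the number of leaves in a smallest De~Morgan formula for $f$. The largest lower bounds on $L$ for explicit functions come from Andreev's method~\cite{And87}, which combines counting with Subbotovskaya's random restrictions~\cite{Sub61}. Following~\cite{IN93,PZ93}, H{\aa}stad~\cite{Has98} used this method to reach $n^{3-o(1)}$. Only the lower-order factors have changed since. Tal proved a tight shrinkage theorem in~\cite{Tal14}, and in~\cite{Tal17} he obtained the bound
\begin{equation}\label{eq:tal}
\Omega\!\left(\frac{n^3}{\log n\,(\log\log n)^2}\right)
\end{equation}
for a function in $\mathsf P$. To our knowledge, this is the current record.

These hard functions are built around parity, and so they lie outside $\ACz$. Filmus, Meir and Tal~\cite{FMT23} showed that parity can be avoided. Their main theorem gives uniform depth-$4$ unbounded fan-in formulas of size $O(n^3)$ whose De~Morgan complexity is $n^{3-o(1)}$, where the $o(1)$ hides a factor of $2^{O(\sqrt{\log n})}$. A function of depth $1$ has formula complexity at most $n$, so the strongest form of their question is the following.
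\begin{quote}
\emph{Can the best formula lower bounds known for $\mathsf P$ be proved for a uniform polynomial-size DNF?}
\end{quote}
Uniformity matters here, since counting gives non-explicit polynomial-size DNFs whose formula complexity exceeds any fixed polynomial.

The proof in~\cite{FMT23} composes a hard function with an inner function whose positive-weight adversary bound is nearly linear. This approach does not suit depth~$2$, because that bound is at most $\sqrt{nw}$ for a DNF of width~$w$~\cite{SS06}.

\subsection{Our results}

We answer the question positively, with a bound slightly larger than~\eqref{eq:tal}. The size of a DNF is its number of literal occurrences, and its width is the length of its longest term.

\begin{theorem}\label{thm:main}
For every constant $\varepsilon>0$ there are functions $h_n\colon\B^n\to\B$ with the following properties.
\begin{enumerate}
\item They have uniform monotone DNFs of size $O(n^{3+\varepsilon})$ and width $O(\log n)$.
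\item $L(h_n)=\Omega\bigl(n^3/(\log n\cdot\log\log n)\bigr)$.
\end{enumerate}
\end{theorem}

The next theorem keeps the size bound of~\cite{FMT23} and improves both their depth and their lower bound. Its DNFs are optimal, up to a polylogarithmic factor, among De~Morgan formulas of all depths.

\begin{theorem}\label{thm:cubic-size}
There are functions $h_n\colon\B^n\to\B$ that have uniform monotone DNFs of size $O(n^3)$ and width $O(\log n)$, and that satisfy $L(h_n)=\Omega(n^3/\log^4 n)$.
\end{theorem}

The exponent $3$ can be approached even with constant width.

\begin{theorem}\label{thm:constant-width}
For every sufficiently large constant $K$ there are functions $h_n\colon\B^n\to\B$ that have uniform monotone DNFs of size $O(n^3)$ and width $K$, and that satisfy $L(h_n)\ge n^{3-O(1/K)}$.
\end{theorem}

The proof of Theorem~\ref{thm:constant-width} gives the same bound for the $K$-XOR problem (Corollary~\ref{cor:xor}). None of our results improves the exponent $3$ itself.

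There are two main ingredients. The first is a shrinkage theorem that asks very little of the set of live variables (Theorem~\ref{thm:shrinkage}). It lets us replace composition by an operation that we call \emph{planting}. Like composition with parity, planting multiplies formula complexity by a quadratic factor, but it maps small DNFs to small DNFs. The second ingredient is a sharper form of the trade-off in~\cite{Tal17} between size and average-case hardness (Theorem~\ref{thm:correlation}). It accounts for the gain over~\eqref{eq:tal}.

\subsubsection{An example: planting along lines}

Let $f$ be a function of $O(\log m)$ bits, and let $\F$ be a field of size $m$. Arrange variables in $w=O(\log m)$ rows, each indexed by $\F$. Each of the $m^2$ lines $y\mapsto a_0+a_1y$ selects one variable from each row. Treat the first few selected variables as an input to $f$, and the others as \emph{triggers}. Let $F$ accept if, on some line, all the triggers equal $1$ and $f$ accepts.

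Now keep the variables of a random line alive, and give random values to all the others. Every other line is very likely to have a trigger set to $0$, so the restricted $F$ usually still contains $f$. On the other hand, the points of a random line are pairwise independent. We show that this alone makes every formula shrink by a factor of about $m^2$. Hence $L(F)$ is about $m^2L(f)$.

\subsection{Related work}

The idea of tailoring the restriction to an $\ACz$ function, so that the function survives while all formulas shrink, is from~\cite{FMT23}. Our shrinkage proof combines two earlier arguments. From~\cite{Has98,FMT23} we take the idea of charging the restricted formula to the lowest places where it is nontrivial. From~\cite{Tal14} we take the use of Fourier concentration and of the granularity of Fourier coefficients. Shrinkage under pseudorandom restrictions was introduced by Impagliazzo, Meka and Zuckerman~\cite{IMZ19}, who derandomize the assigned values too, using a longer seed. We keep the values truly random, but can afford only $O(\log n)$ random bits for the live set.

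Graphs of low-degree polynomials appear as a set system in Andreev's monotone function~\cite{And85} and in Nisan--Wigderson designs~\cite{NW94}. Encoding the table of Andreev's function with a list-decodable code is due to~\cite{KRT17}, and turning the resulting average-case hardness into size is due to~\cite{Tal17}; see also~\cite{Bog18}. Polynomial-size DNFs are known to have quantum query complexity and approximate degree as large as $n^{1-\delta}$~\cite{BS13,She22}, but these measures yield at most quadratic formula lower bounds. We know of no earlier superquadratic bound for an explicit polynomial-size DNF.

\subsection{Paper outline}

Section~\ref{sec:prelim} collects known facts. Section~\ref{sec:main} states our theorems on shrinkage, planting and correlation. Section~\ref{sec:clusters} describes a decomposition of formulas, and Sections~\ref{sec:shrinkage}--\ref{sec:correlation} prove the three theorems. Section~\ref{sec:applications} derives Theorems~\ref{thm:main}--\ref{thm:constant-width}.

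\section{Preliminaries}\label{sec:prelim}

Random variables are set in bold, and logarithms have base $2$. A \emph{formula} is a binary tree of AND and OR gates with literals at the leaves. Its size is its number of leaves. Constant functions have $L=0$. Negating a function does not change $L$, and substituting constants does not increase it. A family of DNFs is \emph{uniform} if its $n$-th member can be printed in space $O(\log n)$.

Counting trees and their labelings gives the following.

\begin{fact}\label{fact:counting}
At most $2(16D)^\sigma$ functions $g\colon\B^D\to\B$ satisfy $L(g)\le\sigma$. In particular, some function of $D\ge2$ bits has formula complexity $\Omega(2^D/\log D)$.
\end{fact}

For a Boolean function $g$ and a set of variables $U$, let $\hat g(U)$ be the Fourier coefficient of $(-1)^g$ at $U$. Let $\deg g$ be the degree of $g$ as a real multilinear polynomial, and put $W_{>d}(g)=\sum_{|U|>d}\hat g(U)^2$.

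\begin{fact}[see {\cite[Section~3.3]{OD14}}]\label{fact:restriction}
If $\rs$ leaves a fixed set $S$ alive and assigns independent uniform bits to the other variables, then
$\E[W_{>d}(g|_{\rs})]=\sum_{U:\,|U\cap S|>d}\hat g(U)^2$.
\end{fact}

\begin{fact}\label{fact:granularity}
If $\deg g\le d$, then every $\hat g(U)$ is an integer multiple of $2^{-d}$, and $L(g)\le 2^{O(d)}$.
\end{fact}

\begin{proof}
The multilinear polynomial of $(-1)^g$ in $0/1$ variables has integer coefficients. Substituting $x_i=(1-(-1)^{x_i})/2$ gives the first claim. It follows that $\sum_U|2^d\hat g(U)|\le\sum_U(2^d\hat g(U))^2=4^d$. Thus $g$ is a majority of at most $4^d$ parities or negated parities, each on at most $d$ variables. Parity and majority have formulas of polynomial size~\cite{Val84}.
\end{proof}

Reichardt~\cite{Rei11} proved that a formula of size $s$ can be evaluated with $O(\sqrt s)$ quantum queries. Error reduction and the polynomial method~\cite{BBCMW01} then give the following.

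\begin{theorem}[\cite{Rei11,BBCMW01}]
If $L(g)\le s$ and $0<\delta\le1/2$, then some real polynomial of degree $O(\sqrt s\log(1/\delta))$ is within $\delta$ of $(-1)^g$ on every input.
\end{theorem}

By Parseval's identity, $W_{>cj\sqrt s}(g)\le4^{-j}$ for an absolute constant $c$ and all $j\ge1$. Summing over $j$ gives the form that we use.

\begin{corollary}\label{cor:moments}
If $L(g)\le s$, then $\sum_U\hat g(U)^2|U|^2=O(s)$ and $\sum_U\hat g(U)^2|U|^3=O(s^{3/2})$.
\end{corollary}

Finally, we need two standard pseudorandom objects. A nonempty multiset $A$ of elements of $\F_{2^r}$ is \emph{$\eta$-biased} if every nontrivial additive character has average at most $\eta$ in absolute value over $A$. Every nonempty multiset is $1$-biased.

\begin{theorem}[\cite{AGHP92}]\label{thm:biased}
For $0<\eta\le1$, an $\eta$-biased multiset in $\F_{2^r}$ of size $O(r^2/\eta^2)$ can be constructed in space $O(r+\log(1/\eta))$.
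\end{theorem}

\begin{theorem}[\cite{GG81,AKS87}]\label{thm:walk}
For every power $N$ of $4$ there is an $8$-regular graph on $N$ vertices, with neighbors computable in space $O(\log N)$, that has the following property. A random walk on $k$ vertices, started at a uniform vertex, avoids any given set of at least $N/4$ vertices with probability at most $2^{-k/30}$.
\end{theorem}

For the constant, note that the nontrivial normalized eigenvalues of the Gabber--Galil graph have absolute value at most $5\sqrt2/8<0.9$~\cite[Theorem~8.2]{HLW06}. The probability is therefore at most $(3/4+0.9/4)^k\le2^{-k/30}$~\cite[Theorem~4.17]{Vad12}.

\section{Main results}\label{sec:main}

\subsection{Scattered restrictions}

A restriction is scattered if its live variables rarely gather inside any given small set.

\begin{definition}\label{def:scattered}
Let $0<p\le1/2$ and $\lambda\ge0$, and let $d\ge1$ be an integer. A random restriction $\rs$ with live set $\bS$ is \emph{$(p,\lambda,d)$-scattered} if the following hold.
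\begin{enumerate}
\item Conditioned on $\bS$, the variables outside $\bS$ receive independent uniform bits.
\item For every set of variables $U$, we have $\Pr\bigl[|\bS\cap U|>d\bigr]\le(p|U|)^3+\lambda(p|U|)^2$.
\end{enumerate}
\end{definition}

\begin{example}
Suppose that the first condition holds. If every three variables are simultaneously alive with probability at most $p^3$, then $\rs$ is $(p,0,2)$-scattered by the union bound. If every two variables are simultaneously alive with probability at most $p^2$, then $\rs$ is $(p,1,1)$-scattered.
\end{example}

\begin{theorem}[Shrinkage under scattered restrictions]\label{thm:shrinkage}
For every Boolean function $g$ and every $(p,\lambda,d)$-scattered restriction $\rs$,
\[
\E\bigl[L(g|_{\rs})\bigr]\le2^{O(d)}\cdot\Bigl(\bigl(1+\lambda\log^2(1/p)\bigr)\cdot p^2L(g)+1\Bigr).
\]
\end{theorem}

For fully independent restrictions this recovers the bound $O(p^2L(g)+1)$ of~\cite{Tal14}.

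\subsection{Planting}

We generalize the example from the introduction in two ways. Using some parabolas in place of lines removes a logarithmic loss. Using cells of several bits in place of single variables leads to constant width.

\begin{definition}\label{def:plant}
Let $f\colon\B^D\to\B$, let $\F$ be the field of size $m=2^r$, let $A$ be a nonempty multiset in $\F$, and let $\ell\ge1$ be an integer. Put
\[
w=\left\lceil\frac{D+3r+1}{\ell}\right\rceil+2,\qquad \tau=w\ell-D\ \ge\ 3r+1+2\ell .
\]
Assume that $w\le m$, and fix distinct $b_1,\dots,b_w\in\F$. Define $f^*\colon\B^{w\ell}\to\B$ by
\[
f^*(z,y_1,\dots,y_\tau)=f(z)\wedge y_1\wedge\dots\wedge y_\tau ,
\]
and call its last $\tau$ inputs \emph{triggers}. Let $\mathcal Q$ be the set of polynomials $Q(y)=a_0+a_1y+a_2y^2$ with $a_0,a_1\in\F$ and $a_2\in A$. The \emph{planted function} has a \emph{cell} $x_{i,c}\in\B^\ell$ for each $i\in[w]$ and $c\in\F$, and is given by
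\[
\Plant_{A,\ell}(f)(x)=\bigvee_{Q\in\mathcal Q}f^*\bigl(x_{1,Q(b_1)},\dots,x_{w,Q(b_w)}\bigr).
\]
\end{definition}

\begin{theorem}[Planting]\label{thm:planting}
In Definition~\ref{def:plant}, suppose that $A$ is $\eta$-biased. Put $\lambda=\min\{1,\eta w\}$ and $F=\Plant_{A,\ell}(f)$. Then
\[
L(f)\le2^{O(\ell)}\cdot\left((1+\lambda r^2)\cdot\frac{L(F)}{m^2}+1\right).
\]
\end{theorem}

In particular, if $\ell=1$, $\eta\le1/(wr^2)$, and $L(f)$ exceeds an absolute constant, then $L(F)=\Omega(m^2L(f))$.

\subsection{Correlation with smaller formulas}

\begin{theorem}[Correlation]\label{thm:correlation}
There is an absolute constant $c_1\ge1$ such that the following holds. Let $f\colon\B^D\to\B$ satisfy $L(f)\le s$, and let $1\le t\le\sqrt s$ be an integer. Then some $G\colon\B^D\to\B$ with $L(G)\le48s/t$ satisfies
\[
\bigl|\E\bigl[(-1)^{f(\bz)}G(\bz)\bigr]\bigr|\ge2^{-c_1t},
\]
where $\bz$ is uniform in $\B^D$.
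\end{theorem}

The argument of~\cite{Tal17} gives correlation $2^{-O(t\log t)}$ with a formula of size $O(s/t)$.

\subsection{Sketch: the lower bound for DNFs}

Part of the input is a table $T$ of $\Theta(n)$ bits. It defines a function $f_T$ of $O(\log n)$ bits, each of whose values is a parity of $O(\log n)$ entries of $T$. The map $(T,z)\mapsto f_T(z)$ thus has a polynomial-size DNF, and so does its planted version. By counting, some $f_T$ has polynomially small correlation with all formulas of size $\Theta(n/\log\log n)$. Theorem~\ref{thm:correlation} turns this into $L(f_T)=\Omega(n\log n/\log\log n)$. Planting with $m=\Theta(n/\log n)$ multiplies this bound by $m^2$.

\section{Decomposing a formula into clusters}\label{sec:clusters}

The proofs of Theorems~\ref{thm:shrinkage} and~\ref{thm:correlation} need a balanced view of a possibly unbalanced formula. We cut the formula as in the balancing arguments of Spira and Brent~\cite{Spi71,Bre74}, but do not rebuild it, so its size does not grow.

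Fix a formula $\phi$ of size at most $s$, and let $\phi_v$ be its subformula at node $v$.

\begin{definition}
A \emph{cluster} is a set of nodes of one of two kinds. A \emph{subformula} $\cl v$ consists of the nodes of $\phi_v$. A \emph{context} $\cl{v,u}$, where $u$ is a proper descendant of $v$, consists of the nodes of $\phi_v$ that are not in $\phi_u$. The \emph{size} $|C|$ of a cluster is the number of leaves of $\phi$ that it contains.

For a context $C=\cl{v,u}$ and $\sigma\in\B$, let $C^\sigma$ be the function computed at $v$ when $\phi_u$ is replaced by the constant $\sigma$. For a subformula $C=\cl v$, put $C^0=C^1=\phi_v$.
\end{definition}

We have $L(C^\sigma)\le|C|$. Since the gates are monotone, a context $C=\cl{v,u}$ satisfies
\begin{equation}\label{eq:context}
C^0\le\phi_v\le C^1\qquad\text{and}\qquad\phi_v=C^0\vee(C^1\wedge\phi_u).
\end{equation}
To \emph{collapse} a family of disjoint clusters, replace each subformula $C$ in the family by a leaf labeled $C^0$, and each context $C$ by $C^0\vee(C^1\wedge\,\cdot\,)$, which has two new leaves. By~\eqref{eq:context}, this preserves the function computed.

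\begin{lemma}\label{lem:split}
Every cluster $C$ with $|C|\ge2$ contains at most five disjoint clusters, each of size at most $|C|/2$, that together contain all the leaves in $C$.
\end{lemma}

\begin{proof}
We regard $\cl{v,v}$ as empty and omit it when it occurs. If $C=\cl v$, let $y$ be a lowest node of $\phi_v$ such that $\phi_y$ has more than $|C|/2$ leaves. Then $y$ is a gate, and we take $\cl{v,y}$ and the subformulas at the two children of $y$.

If $C=\cl{v,u}$, let $y$ be the lowest node on the path from $v$ to $u$ with $|\cl{v,y}|\le|C|/2$. Then $y\ne u$. Let $y'$ be the child of $y$ on the path, and let $y''$ be its other child. We have $|\cl{v,y'}|>|C|/2$, and hence $|\cl{y',u}|<|C|/2$. Take $\cl{v,y}$, $\cl{y',u}$ and $\cl{y''}$. If $\cl{y''}$ has size greater than $|C|/2$, split it into at most three clusters by the first case.
\end{proof}

Fix such a splitting for each cluster, and call the resulting clusters its \emph{parts}. Starting from all of $\phi$ and splitting down to size $1$ gives a tree of clusters, the \emph{hierarchy}. From now on, all clusters belong to the hierarchy. We use three properties.
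\begin{enumerate}
\item[(H1)] If $|C|\ge2$, then $C^0$ and $C^1$ are Boolean combinations of the at most ten functions $P^\sigma$, where $P$ is a part of $C$. To see this, collapse the parts.
\item[(H2)] If a family $\mathcal F$ of disjoint clusters contains all the leaves of $\phi$, then every restriction $\rho$ satisfies $L(\phi|_\rho)\le\sum_{C\in\mathcal F}\bigl(L(C^0|_\rho)+L(C^1|_\rho)\bigr)$. To see this, collapse $\mathcal F$.
\item[(H3)] For every $a>0$, the clusters with size in $(a,2a]$ are disjoint, so there are at most $s/a$ of them. Indeed, none of them is an ancestor of another in the hierarchy.
\end{enumerate}

\section{Proof of the shrinkage theorem}\label{sec:shrinkage}

In this section we prove Theorem~\ref{thm:shrinkage}. The difficulty is that a restricted function of large degree may have tiny Fourier weight above level $d$, in which case Definition~\ref{def:scattered} says little about it. We avoid such functions by looking only at the lowest clusters whose degree exceeds $d$.

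We may assume that $g$ is not constant. Let $\phi$ be a formula for $g$ of size $s=L(g)$. Given the restriction $\rs$, call a cluster $C$ \emph{light} if both $C^0|_{\rs}$ and $C^1|_{\rs}$ have degree at most $d$, and \emph{heavy} otherwise. Clusters of size $1$ are light. Call a cluster \emph{critical} if it is heavy and all its parts are light.

\begin{lemma}\label{lem:critical}
Every cluster $C$ satisfies
$\Pr[C\text{ is critical}]\le2^{O(d)}\bigl((p^2|C|)^{3/2}+\lambda p^2|C|\bigr)$.
\end{lemma}

\begin{proof}
Suppose that $C$ is critical. By (H1), both $C^0|_{\rs}$ and $C^1|_{\rs}$ have degree at most $10d$. One of them has a nonzero Fourier coefficient above level $d$. By Fact~\ref{fact:granularity}, this coefficient has absolute value at least $2^{-10d}$. Markov's inequality and Fact~\ref{fact:restriction} therefore give
\[
\Pr[C\text{ is critical}]\le2^{20d}\sum_{\sigma\in\B}\E\bigl[W_{>d}(C^\sigma|_{\rs})\bigr]
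=2^{20d}\sum_{\sigma\in\B}\sum_U\widehat{C^\sigma}(U)^2\cdot\Pr\bigl[|\bS\cap U|>d\bigr].
\]
The last probability is at most $p^3|U|^3+\lambda p^2|U|^2$. Since $L(C^\sigma)\le|C|$, Corollary~\ref{cor:moments} completes the proof.
\end{proof}

Let $\mathbf h$ be the number of heavy clusters. Descend the hierarchy from its root, stopping on each branch at the first light cluster. We stop at no more than $5\mathbf h+1$ clusters. They are disjoint and contain all the leaves of $\phi$. By (H2) and Fact~\ref{fact:granularity},
\begin{equation}\label{eq:size-heavy}
L(g|_{\rs})\le2^{O(d)}(\mathbf h+1).
\end{equation}

It remains to bound $\E[\mathbf h]$. By (H3), at most $\sum_{j\ge0}2^{-j}p^2s=2p^2s$ clusters have size greater than $p^{-2}$. Say that any other cluster $C$ has \emph{scale} $j$ if $2^{-j-1}<p^2|C|\le2^{-j}$. The scales satisfy $0\le j\le2\log(1/p)$, and by (H3) at most $2^{j+1}p^2s$ clusters have scale $j$.

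Every heavy cluster is critical or has a critical descendant, found by moving to heavy parts for as long as possible. Sizes at least double along each upward step. Hence a cluster of scale $j$ has at most $j+1$ ancestors of size at most $p^{-2}$, counting itself. By Lemma~\ref{lem:critical},
\begin{align*}
\E[\mathbf h]&\le2p^2s+2^{O(d)}\sum_{0\le j\le2\log(1/p)}(j+1)\cdot2^{j+1}p^2s\cdot\bigl(2^{-3j/2}+\lambda2^{-j}\bigr)\\
&\le2^{O(d)}\bigl(1+\lambda\log^2(1/p)\bigr)\,p^2s .
\end{align*}
Together with~\eqref{eq:size-heavy}, this proves Theorem~\ref{thm:shrinkage}.\qed

\section{Proof of the planting theorem}\label{sec:planting}

In this section we prove Theorem~\ref{thm:planting}, using the notation of Definition~\ref{def:plant}. Choose $\ba_0,\ba_1\in\F$ and $\ba_2\in A$ uniformly and independently, and put $\bQ(y)=\ba_0+\ba_1y+\ba_2y^2$. Let $\rs$ keep alive the bits of the cells $x_{i,\bQ(b_i)}$ for $i\in[w]$, and assign independent uniform bits elsewhere. We show that $f$ survives this restriction, and that formulas shrink under it.

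\begin{lemma}\label{lem:survive}
With probability at least $1/2$, the function $F|_{\rs}$ equals $f^*$ on the live variables.
\end{lemma}

\begin{proof}
Condition on $\bQ=Q$. Any other $Q'\in\mathcal Q$ agrees with $Q$ on at most two points. So at least $\tau-2\ell\ge3r+1$ triggers in the disjunct of $Q'$ receive random values. They are all $1$ with probability at most $1/(2m^3)$. Since $|\mathcal Q|\le m^3$, with probability at least $1/2$ all the disjuncts other than that of $Q$ become identically $0$.
\end{proof}

\begin{lemma}\label{lem:scattered}
The restriction $\rs$ is $(1/m,\lambda,2\ell)$-scattered.
\end{lemma}

\begin{proof}
Fix a set of variables $U$. Let $U_i$ be the set of $c\in\F$ such that the cell $x_{i,c}$ meets $U$. Put $\mu_i=|U_i|/m$ and $\mu=\sum_i\mu_i$, so that $\mu\le|U|/m$. If $|\bS\cap U|>2\ell$, then $\bQ(b_i)\in U_i$ for at least three indices $i$. It suffices to bound the probability of the latter event both by $\mu^2$ and by $\mu^3+\eta w\mu^2$.

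The values $\bQ(b_i)$ are uniform and pairwise independent, so the first bound is a union bound over pairs.

For the second bound, fix $i<j<k$, and put $\mathbf c=\bQ(b_i)$ and $\mathbf u=\ba_1+\ba_2(b_i+b_j)$. Then $\mathbf c,\mathbf u,\ba_2$ are independent, and the first two are uniform in $\F$. Writing $\mathbf v=\ba_2(b_k-b_j)$, we have
\[
\bQ(b_j)=\mathbf c+(b_j-b_i)\,\mathbf u,\qquad \bQ(b_k)=\mathbf c+(b_k-b_i)(\mathbf u+\mathbf v).
\]
Once $\mathbf c$ is fixed, the events $\bQ(b_j)\in U_j$ and $\bQ(b_k)\in U_k$ thus take the form $\mathbf u\in V$ and $\mathbf u+\mathbf v\in V'$, for sets $V,V'\subseteq\F$ of densities $\mu_j,\mu_k$. Multiplication by a nonzero constant permutes the nontrivial additive characters, so $\mathbf v$ is $\eta$-biased. Expanding the $0/1$ indicators of $V$ and $V'$ in characters $\chi$, and using Cauchy--Schwarz and Parseval, we get
\[
\Pr[\mathbf u\in V,\ \mathbf u+\mathbf v\in V']
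=\sum_\chi\E[1_V\chi]\cdot\E[1_{V'}\chi]\cdot\E[\chi(\mathbf v)]
\le\mu_j\mu_k+\eta\sqrt{\mu_j\mu_k}.
\]
A union bound over triples now gives
\[
\sum_{i<j<k}\mu_i\bigl(\mu_j\mu_k+\eta\sqrt{\mu_j\mu_k}\bigr)
\le\mu^3+\eta\mu\Bigl(\sum_j\sqrt{\mu_j}\Bigr)^2\le\mu^3+\eta w\mu^2.\qedhere
\]
\end{proof}

Setting the triggers to $1$ shows that $L(f^*)\ge L(f)$. So Lemma~\ref{lem:survive} gives $L(f)\le2\,\E[L(F|_{\rs})]$. By Lemma~\ref{lem:scattered}, we may bound this expectation using Theorem~\ref{thm:shrinkage} with $p=2^{-r}$ and $d=2\ell$. This proves Theorem~\ref{thm:planting}.\qed

\section{Proof of the correlation theorem}\label{sec:correlation}

In this section we prove Theorem~\ref{thm:correlation}. As in~\cite{Tal17}, we cut the formula into pieces of size at most $s/t^2$, represent $f$ by a polynomial of degree $O(t)$ in the pieces, and select one monomial. The new point is that the absolute values of the coefficients sum to only $2^{O(t)}$.

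We obtain the polynomial from a matrix whose kernel detects the value of the formula. This is the method behind quantum algorithms for formula evaluation~\cite{FGG08,ACRSZ10,Rei11,JK17}. Building the matrix on the hierarchy of clusters keeps its rows sparse and the degree $O(t)$, even when the formula is unbalanced.

If $f$ is constant, take $G=1$. Otherwise, let $\phi$ be a formula for $f$ of size at most $s$. Call a cluster \emph{large} if its size exceeds $s/t^2$. Since $s/t^2\ge1$, large clusters have parts. Call a cluster \emph{terminal} if it is not large, and is either the root of the hierarchy or a part of a large cluster. Only large and terminal clusters are used in this section.

Give each subformula $C$ one \emph{port} $(C,0)$, and each context $C$ two ports $(C,0)$ and $(C,1)$. The function of a port $e=(C,\sigma)$ is $g_e=C^\sigma$. Let $\mathcal E$ be the set of ports, and let $o$ be the port of the root cluster.

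\subsection{Certificates}

A \emph{$1$-tree} is a set of nodes of $\phi$ obtained by starting at the root and continuing to both children of each AND gate reached, and to exactly one child of each OR gate reached. A \emph{$0$-tree} is defined with AND and OR exchanged. If $f(z)=\sigma$, then some $\sigma$-tree has all its nodes evaluating to $\sigma$ on $z$. We say that such a tree \emph{certifies} $z$. A $1$-tree and a $0$-tree intersect in a single root-to-leaf path, as in the Karchmer--Wigderson game~\cite{KW90}.

For a $1$-tree $X$ and a $0$-tree $Y$, let $X_v,Y_v\in\B$ indicate whether they contain the node $v$. Define $\alpha(X),\beta(Y)\in\B^{\mathcal E}$ by the following table.
\[
\begin{array}{ll|cc}
\text{cluster}&\text{port }e&\alpha_e&\beta_e\\\hline
C=\cl v&(C,0)&X_v&Y_v\\
C=\cl{v,u}&(C,0)&X_v-X_u&Y_v\\
C=\cl{v,u}&(C,1)&X_u&Y_v-Y_u
\end{array}
\]

\begin{claim}\label{claim:conservation}
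For every large cluster $C$ and all $X,Y$, the sum of $\alpha_e\beta_e$ over the ports of $C$ equals its sum over the ports of the parts of $C$.
\end{claim}

\begin{proof}
The sum over the ports of $\cl v$ is $X_vY_v$, and the sum over the ports of $\cl{v,u}$ is $X_vY_v-X_uY_u$. In both cases, it indicates whether the path $X\cap Y$ ends at a leaf in the cluster. The parts of $C$ partition the leaves in $C$.
\end{proof}

\begin{claim}\label{claim:valid}
If $X$ certifies $z$ and $\alpha_e=1$, then $g_e(z)=1$. If $Y$ certifies $z$ and $\beta_e=1$, then $g_e(z)=0$.
\end{claim}

\begin{proof}
This is immediate for subformulas, so let $C=\cl{v,u}$. If $X$ contains $v$ but not $u$, then its leaves force the value $1$ at $v$ whatever the value at $u$, so $C^0(z)=1$. If $X$ contains $u$, then it contains $v$, so $C^1(z)\ge\phi_v(z)=1$. Dually, $Y_v=1$ gives $C^0(z)\le\phi_v(z)=0$, and $Y_v-Y_u=1$ gives $C^1(z)=0$.
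\end{proof}

\subsection{Weights}

The next claim uses the usual weighting of a read-once formula by subformula sizes; compare~\cite{BS04,JK17}.

\begin{claim}\label{claim:marked}
Consider a binary tree of AND and OR gates with $M$ marked leaves. There are positive weights $\omega_e$ on the marked leaves such that $\sum\omega_e\le1$ over the marked leaves of any $1$-tree, and $\sum1/\omega_e\le M$ over the marked leaves of any $0$-tree.
\end{claim}

\begin{proof}
We use induction. There is nothing to do if $M=0$, and a tree consisting of one marked leaf gets weight $1$. Otherwise, let the two subtrees of the root have $M_1$ and $M_2$ marked leaves. At an OR gate, keep their weights. A $1$-tree enters one subtree, and a $0$-tree has sum at most $M_1+M_2$. At an AND gate, multiply the weights in subtree $i$ by $M_i/M$. A $1$-tree then has sum at most $M_1/M+M_2/M=1$. A $0$-tree enters one subtree $i$, and has sum at most $M_i\cdot M/M_i=M$, or sum $0$ if $M_i=0$.
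\end{proof}

\begin{lemma}\label{lem:weights}
There are positive weights $(\omega_e)_{e\in\mathcal E}$ with $\omega_o=1$ such that all $X,Y$ satisfy
\[
\sum_{e\in\mathcal E}\omega_e\,\alpha_e(X)\le5,\qquad\sum_{e\in\mathcal E}\beta_e(Y)/\omega_e\le36t^2 .
\]
\end{lemma}

\begin{proof}
For $j\ge0$, let $\mathcal F_j$ consist of the parts of the clusters whose size lies in $(2^js/t^2,\,2^{j+1}s/t^2]$. Each port other than $o$ belongs to a cluster in exactly one $\mathcal F_j$. By (H3), the clusters in $\mathcal F_j$ are disjoint and have at most $10t^2/2^j$ ports in total.

Collapse $\mathcal F_j$ and mark the new leaves, which correspond to these ports. A $1$-tree $X$ of $\phi$ induces a $1$-tree of the collapsed formula: on reaching $C^0\vee(C^1\wedge\,\cdot\,)$ for $C=\cl{v,u}$, it takes the AND gate if $X_u=1$, and the leaf $C^0$ otherwise. Its marked leaves are exactly the ports with $\alpha_e=1$. Likewise, $Y$ induces a $0$-tree that takes the leaf $C^1$ at this AND gate exactly when $Y_u=0$. Its marked leaves are exactly the ports with $\beta_e=1$.

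Give the ports of $\mathcal F_j$ the weights from Claim~\ref{claim:marked}, multiplied by $2^{-j/2}$. They contribute at most $2^{-j/2}$ to the first sum and at most $10t^2\,2^{-j/2}$ to the second. The port $o$ contributes $1$ to each sum, and $\sum_{j\ge0}2^{-j/2}<3.5$.
\end{proof}

Define $a(X),b(Y)\in\R^{\mathcal E}$ by $a_e=\sqrt{\omega_e}\,\alpha_e$ and $b_e=\beta_e/\sqrt{\omega_e}$. Then $a_o=b_o=1$, $\|a\|^2\le5$ and $\|b\|^2\le36t^2$.

\subsection{A sparse matrix}

For each cluster $C$, we define a set of ports $\mathcal E_C$, vectors $b^C(Y)\in\R^{\mathcal E}$ supported on $\mathcal E_C$, and an orthogonal projection $P_C$ supported on $\mathcal E_C\times\mathcal E_C$.
\begin{itemize}
\item If $C$ is large, then $\mathcal E_C$ consists of the ports of $C$ and of its parts. The vector $b^C(Y)$ equals $b(Y)$ on the ports of $C$, and $-b(Y)$ on the ports of its parts. The matrix $P_C$ projects onto the span of the vectors $b^C(Y)$, taken over all $0$-trees $Y$. It does not depend on the input $z$.
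\item If $C$ is terminal, then $\mathcal E_C$ consists of the ports of $C$, and $b^C(Y)$ equals $b(Y)$ there. The matrix $P_C=P_C(z)$ is diagonal, with entry $1-g_e(z)$ at each $e\in\mathcal E_C$.
\end{itemize}
We have $|\mathcal E_C|\le12$, and each port lies in at most two of these sets. Hence the symmetric matrix
\[
H(z)=\frac12\sum_CP_C
\]
has all its eigenvalues in $[0,1]$.

\begin{lemma}\label{lem:spectral}
If $f(z)=1$, then the kernel of $H(z)$ contains a vector $a$ with $a_o=1$ and $\|a\|^2\le5$. If $f(z)=0$, then every $\xi\in\R^{\mathcal E}$ satisfies $\xi_o^2\le144t^2\cdot\xi^{\top}H(z)\xi$.
\end{lemma}

\begin{proof}
Suppose that $f(z)=1$, and let $a=a(X)$ for a $1$-tree $X$ that certifies $z$. For large $C$, Claim~\ref{claim:conservation} says that $a$ is orthogonal to every $b^C(Y)$, so $P_Ca=0$. For terminal $C$, Claim~\ref{claim:valid} gives $P_Ca=0$.

Suppose that $f(z)=0$, and let $b^C=b^C(Y)$ for a $0$-tree $Y$ that certifies $z$. Then $P_Cb^C=b^C$, by definition for large $C$ and by Claim~\ref{claim:valid} for terminal $C$. In $\sum_Cb^C$, every coordinate other than $o$ appears once with each sign. So this sum is the unit vector $\mathrm e_o$. Moreover, $\sum_C\|b^C\|^2\le2\|b\|^2\le72t^2$. By Cauchy--Schwarz,
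\[
\xi_o^2=\Bigl(\sum_C(P_C\xi)^{\top}b^C\Bigr)^2\le72t^2\sum_C\|P_C\xi\|^2=144t^2\cdot\xi^{\top}H(z)\xi.\qedhere
\]
\end{proof}

\subsection{Selecting a monomial}

Let $q=48t$, let $\mathrm{Ch}_q$ be the Chebyshev polynomial of the first kind of degree $q$, and put
\[
\kappa(y)=\frac{1-\mathrm{Ch}_q(1-2y)}{2q^2y}.
\]
This is a polynomial of degree $q-1$, and $\kappa(\sin^2\theta)=\sin^2(q\theta)/(q^2\sin^2\theta)$. Hence $\kappa(0)=1$, and for $y\in[0,1]$ we have $\kappa(y)\ge0$ and $y\kappa(y)\le q^{-2}$. By the Chebyshev recurrence, the absolute values of its coefficients sum to $2^{O(q)}$. Define
\[
R(z)=\mathrm e_o^{\top}\kappa(H(z))\,\mathrm e_o\ \ge\ 0 .
\]

If $f(z)=1$, then $R(z)$ is at least the squared length of the projection of $\mathrm e_o$ on the kernel of $H(z)$. By Lemma~\ref{lem:spectral}, this is at least $1/5$. If $f(z)=0$, apply Lemma~\ref{lem:spectral} to $\xi=\kappa(H(z))\,\mathrm e_o$. This gives
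\[
R(z)^2\le144t^2\cdot\mathrm e_o^{\top}H(z)\,\kappa(H(z))^2\,\mathrm e_o\le\frac{144t^2}{q^2}R(z)=\frac{R(z)}{16},
\]
so $R(z)\le1/16$. In both cases,
\begin{equation}\label{eq:margin}
(-1)^{f(z)}\Bigl(\frac18-R(z)\Bigr)\ge\frac1{16}.
\end{equation}

Each entry of $H(z)$ is a constant, or a constant plus $\frac12(1-g_e(z))$ for a port $e$ of a terminal cluster. The entries of an orthogonal projection lie in $[-1,1]$, so the absolute values of the coefficients in any row of $H(z)$ sum to at most $12$. Expanding the matrix product shows that $(H(z)^j)_{o,o}$ is a linear combination of products of at most $j$ of the functions $1-g_e$, with coefficients of total absolute value at most $12^j$.

It follows that $\frac18-R$ is a linear combination of products of at most $q$ of these functions, with coefficients of total absolute value $2^{O(t)}$. Averaging~\eqref{eq:margin} over $z$, we find such a product $G$ with $|\E[(-1)^{f(\bz)}G(\bz)]|\ge2^{-O(t)}$. The function $G$ is a conjunction, possibly empty, of at most $q$ functions of formula complexity at most $s/t^2$. Hence $L(G)\le48s/t$, which proves Theorem~\ref{thm:correlation}.\qed

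\section{Applications}\label{sec:applications}

\subsection{A hard function with a small DNF}

Let $N$ be a power of $4$, let $1\le k\le\log N$, and put $D=\log N+4k-3$. Read a string $z\in\B^D$ as a walk $v_1,\dots,v_k$ in the graph of Theorem~\ref{thm:walk}, which takes $\log N+3(k-1)$ bits, followed by bits $u_1,\dots,u_k$. For a table $T\in\B^N$, define
\[
f_T(z)=\bigoplus_{j=1}^k u_j\,T_{v_j}.
\]
This is the expander-walk encoding used by Naor and Naor~\cite{NN93}. The map $(T,z)\mapsto f_T(z)$ has a DNF with one term for each value of $z$ and each accepting assignment to $T_{v_1},\dots,T_{v_k}$. This DNF has at most $2^{5k}N$ terms, and width at most $D+k$.

\begin{lemma}\label{lem:hard-table}
If $N$ is sufficiently large and $90c_1\le k\le\log N$, then some $T\in\B^N$ satisfies $L(f_T)=\Omega(kN/\log\log N)$.
\end{lemma}

\begin{proof}
Put $\gamma=2^{-k/90}\le1/2$ and $\psi_T=(-1)^{f_T}$. Averaging over $u_1,\dots,u_k$ shows that $\E[\psi_T\psi_{T'}]$ is the probability that the walk avoids all positions where $T$ and $T'$ differ. If there are at least $N/4$ such positions, then Theorem~\ref{thm:walk} gives $0\le\E[\psi_T\psi_{T'}]\le\gamma^3\le\gamma^2/2$.

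Say that $G\colon\B^D\to\B$ \emph{detects} $T$ if $|\E[\psi_TG]|\ge\gamma$. Fix $G$, and let $T^{(1)},\dots,T^{(M)}$ be a maximal set of detected tables at pairwise distance at least $N/4$. For suitable signs, Cauchy--Schwarz gives
\[
M^2\gamma^2\le\Bigl(\E\Bigl[G\cdot\sum_i\pm\psi_{T^{(i)}}\Bigr]\Bigr)^2\le\E\Bigl[\Bigl(\sum_i\pm\psi_{T^{(i)}}\Bigr)^2\Bigr]\le M+\frac{M^2\gamma^2}2 .
\]
So $M\le2/\gamma^2\le2N$. By maximality, every detected table is within distance $N/4$ of some $T^{(i)}$. A Hamming ball of radius $N/4$ has at most $2^{0.82N}$ points, so $G$ detects at most $2N\cdot2^{0.82N}$ tables.

Let $\sigma=N/(10\log(16D))$. By Fact~\ref{fact:counting}, the functions $G$ with $L(G)\le\sigma$ together detect at most $4N\cdot2^{0.92N}<2^N$ tables. Choose a table $T$ that none of them detects.

Put $t=\lfloor k/(90c_1)\rfloor\ge1$ and $s=\sigma t/48$. For large $N$ we have $t\le\sqrt s$. If $L(f_T)\le s$, then Theorem~\ref{thm:correlation} gives a function $G$ with $L(G)\le\sigma$ and $|\E[\psi_TG]|\ge2^{-c_1t}\ge\gamma$, contrary to the choice of $T$. Hence $L(f_T)>s$. Since $D\le5\log N$, we have $s=\Omega(kN/\log\log N)$.
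\end{proof}

\subsection{Formula lower bounds for DNFs}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:cubic-size}]
Let $n$ be sufficiently large. Let $N$ be the largest power of $4$ that is at most $n/4$, and let $m=2^r$ be the largest power of $2$ that is at most $n/(40\log n)$. Below we choose an integer $k$ with $90c_1\le k\le\log N$, and an $\eta$-biased multiset $A$ in $\F_m$. Define
\[
h(T,x)=\Plant_{A,1}(f_T)(x).
\]
Here $w=D+3r+3\le10\log n\le m$, so $h$ is well defined and has $N+mw\le n/2$ variables.

Substituting the DNF of $(T,z)\mapsto f_T(z)$ into Definition~\ref{def:plant} gives a DNF for $h$. It has at most $m^2|A|\cdot2^{5k}N$ terms, each of width at most $w+k=O(\log n)$. Its size is therefore
\begin{equation}\label{eq:upper}
O\bigl(|A|\cdot2^{5k}\cdot n^3/\log n\bigr).
\end{equation}
For each variable, introduce a new variable that replaces all its negated occurrences, and add dummy variables to reach $n$. Let $h_n$ be the function computed by the resulting monotone DNF. Substituting the negated variables back shows that $L(h_n)\ge L(h)$. The terms are indexed by strings of $O(\log n)$ bits. The field arithmetic, the walks and the multisets chosen below are computable in space $O(\log n)$. So the DNF is uniform.

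Now fix $T$ to the table from Lemma~\ref{lem:hard-table}. Since $L(f_T)\to\infty$, Theorem~\ref{thm:planting} with $\lambda=\min\{1,\eta w\}$ gives
\begin{equation}\label{eq:lower}
L(h_n)\ge L\bigl(\Plant_{A,1}(f_T)\bigr)=\Omega\!\left(\frac{m^2L(f_T)}{1+\lambda r^2}\right)
=\Omega\!\left(\frac{k}{1+\lambda r^2}\cdot\frac{n^3}{\log^2n\,\log\log n}\right).
\end{equation}

For Theorem~\ref{thm:main}, we may assume that $\varepsilon\le1$. Take $k=\lfloor(\varepsilon/6)\log N\rfloor$ and $\eta=1/(wr^2)$, and let $A$ be given by Theorem~\ref{thm:biased}. Then $|A|=O(\log^8n)$ and $\lambda r^2=1$. So~\eqref{eq:upper} is $O(n^{3+\varepsilon})$, and~\eqref{eq:lower} is $\Omega(n^3/(\log n\log\log n))$.

For Theorem~\ref{thm:cubic-size}, take $k=\lfloor\frac15\log\log n\rfloor$, $A=\{0\}$ and $\eta=1$. Then~\eqref{eq:upper} is $O(n^3)$, and~\eqref{eq:lower} is $\Omega(n^3/\log^4n)$.
\end{proof}

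\begin{remark}
The factor $\log\log n$ that remains in Theorem~\ref{thm:main} comes from Fact~\ref{fact:counting}: naming one of $O(\log n)$ variables at a leaf takes that many bits. We do not know how to remove it.
\end{remark}

\subsection{Constant width}

\begin{proof}[Proof of Theorem~\ref{thm:constant-width}]
Let $m=2^r$ be large, and put $D=r$, $A=\{0\}$ and $\ell=\lceil(4r+1)/(K-3)\rceil$. For large $r$ we have $w=K-1$ and $2^\ell=m^{O(1/K)}$. By Fact~\ref{fact:counting}, some $f\colon\B^r\to\B$ has $L(f)=\Omega(m/\log r)$. Let $F=\Plant_{A,\ell}(f)$. Theorem~\ref{thm:planting} gives
\[
\Omega(m/\log r)\le m^{O(1/K)}\left((1+r^2)\frac{L(F)}{m^2}+1\right).
\]
For sufficiently large $K$, the additive term is negligible compared with the left-hand side. Hence
\begin{equation}\label{eq:constant}
L(F)\ge m^{3-O(1/K)}.
\end{equation}

Introduce a variable $T_z$ for each $z\in\B^r$, and a variable $y_{i,c,\pi}$ for each $i\in[w]$, $c\in\F$ and $\pi\in\B^\ell$. Let $\pi_i(z)$ be the $i$-th block of $\ell$ bits in the string $(z,1^\tau)$. Define
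\[
h=\bigvee_{Q\in\mathcal Q}\ \bigvee_{z\in\B^r}\Bigl(T_z\wedge\bigwedge_{i=1}^wy_{i,Q(b_i),\pi_i(z)}\Bigr).
\]
This is a uniform monotone DNF with $m^3$ terms of width $K$. Set $T$ to the truth table of $f$, and replace each $y_{i,c,\pi}$ by the conjunction of $\ell$ literals that expresses $x_{i,c}=\pi$. This turns $h$ into $F$, so $L(h)\ge L(F)/\ell$.

Given $n$, choose the largest $r$ for which the number of variables $m+wm2^\ell$ is at most $n$, and add dummy variables. Then $n^{1-O(1/K)}\le m\le n$, and the theorem follows from~\eqref{eq:constant}.
\end{proof}

In the \emph{$K$-XOR problem}, the input consists of $K$ lists of $m$ binary vectors. The question is whether one can choose a vector from each list so that the chosen vectors sum to zero modulo~$2$.

\begin{corollary}\label{cor:xor}
Let $K$ be a sufficiently large constant, and let $m$ range over the powers of $2$. Then $K$-XOR on vectors of length $2K\log m$ has formula complexity at least $n^{3-O(1/K)}$, where $n=2K^2m\log m$ is the input length.
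\end{corollary}

\begin{proof}
We show that the function $F$ in~\eqref{eq:constant} is a restriction of $K$-XOR. Choose a linear map $\Lambda\colon\F^w\to\F^{w-2}$ whose kernel is $\{(Q(b_1),\dots,Q(b_w)):Q\in\mathcal Q\}$, and write $\Lambda(c_1,\dots,c_w)=\sum_i\Lambda_i(c_i)$. We use vectors in $\F^{w-2}\times\B^{w\ell}$, padded with zeros to $2Kr$ bits.

For $i\le w=K-1$, list $i$ has one vector for each $c\in\F$. Its first component is $\Lambda_i(c)$. Its second component has the variables $x_{i,c}$ in block $i$ and zeros elsewhere. The last list consists of the vectors $(0,(z,1^\tau))$ with $f(z)=1$, repeated as needed. A choice of vectors sums to zero exactly when the chosen cells lie on some $Q\in\mathcal Q$ and spell the string $(z,1^\tau)$ chosen from the last list. Such a choice exists if and only if $F(x)=1$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AKS87} M.~Ajtai, J.~Koml\'os, and E.~Szemer\'edi. Deterministic simulation in LOGSPACE. In \emph{Proc.\ 19th STOC}, 1987.

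\bibitem{AGHP92} N.~Alon, O.~Goldreich, J.~H{\aa}stad, and R.~Peralta. Simple constructions of almost $k$-wise independent random variables. \emph{Random Struct.\ Algor.}, 3(3), 1992.

\bibitem{ACRSZ10} A.~Ambainis, A.~M. Childs, B.~W. Reichardt, R.~\v{S}palek, and S.~Zhang. Any AND-OR formula of size $N$ can be evaluated in time $N^{1/2+o(1)}$ on a quantum computer. \emph{SIAM J.\ Comput.}, 39(6), 2010.

\bibitem{And85} A.~E. Andreev. On a method for obtaining lower bounds for the complexity of individual monotone functions. \emph{Soviet Math.\ Doklady}, 31, 1985.

\bibitem{And87} A.~E. Andreev. On a method for obtaining more than quadratic effective lower bounds for the complexity of $\pi$-schemes. \emph{Moscow Univ.\ Math.\ Bull.}, 42(1), 1987.

\bibitem{BS04} H.~Barnum and M.~Saks. A lower bound on the quantum query complexity of read-once functions. \emph{J.\ Comput.\ System Sci.}, 69(2), 2004.

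\bibitem{BBCMW01} R.~Beals, H.~Buhrman, R.~Cleve, M.~Mosca, and R.~de~Wolf. Quantum lower bounds by polynomials. \emph{J.\ ACM}, 48(4), 2001.

\bibitem{BS13} A.~Belovs and R.~\v{S}palek. Adversary lower bound for the $k$-sum problem. In \emph{Proc.\ 4th ITCS}, 2013.

\bibitem{Bog18} A.~Bogdanov. Small bias requires large formulas. In \emph{Proc.\ 45th ICALP}, 2018.

\bibitem{Bre74} R.~P. Brent. The parallel evaluation of general arithmetic expressions. \emph{J.\ ACM}, 21(2), 1974.

\bibitem{FGG08} E.~Farhi, J.~Goldstone, and S.~Gutmann. A quantum algorithm for the Hamiltonian NAND tree. \emph{Theory of Computing}, 4, 2008.

\bibitem{FMT23} Y.~Filmus, O.~Meir, and A.~Tal. Shrinkage under random projections, and cubic formula lower bounds for $\ACz$. \emph{Theory of Computing}, 19(7), 2023. arXiv:2012.02210.

\bibitem{GG81} O.~Gabber and Z.~Galil. Explicit constructions of linear-sized superconcentrators. \emph{J.\ Comput.\ System Sci.}, 22(3), 1981.

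\bibitem{Has98} J.~H{\aa}stad. The shrinkage exponent of De~Morgan formulas is 2. \emph{SIAM J.\ Comput.}, 27(1), 1998.

\bibitem{HLW06} S.~Hoory, N.~Linial, and A.~Wigderson. Expander graphs and their applications. \emph{Bull.\ Amer.\ Math.\ Soc.}, 43(4), 2006.

\bibitem{IMZ19} R.~Impagliazzo, R.~Meka, and D.~Zuckerman. Pseudorandomness from shrinkage. \emph{J.\ ACM}, 66(2), 2019.

\bibitem{IN93} R.~Impagliazzo and N.~Nisan. The effect of random restrictions on formula size. \emph{Random Struct.\ Algor.}, 4(2), 1993.

\bibitem{JK17} S.~Jeffery and S.~Kimmel. Quantum algorithms for graph connectivity and formula evaluation. \emph{Quantum}, 1, 2017.

\bibitem{KW90} M.~Karchmer and A.~Wigderson. Monotone circuits for connectivity require super-logarithmic depth. \emph{SIAM J.\ Discr.\ Math.}, 3(2), 1990.

\bibitem{KRT17} I.~Komargodski, R.~Raz, and A.~Tal. Improved average-case lower bounds for De~Morgan formula size: matching worst-case lower bound. \emph{SIAM J.\ Comput.}, 46(1), 2017.

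\bibitem{NN93} J.~Naor and M.~Naor. Small-bias probability spaces: efficient constructions and applications. \emph{SIAM J.\ Comput.}, 22(4), 1993.

\bibitem{NW94} N.~Nisan and A.~Wigderson. Hardness vs randomness. \emph{J.\ Comput.\ System Sci.}, 49(2), 1994.

\bibitem{OD14} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge Univ.\ Press, 2014.

\bibitem{PZ93} M.~Paterson and U.~Zwick. Shrinkage of De~Morgan formulae under restriction. \emph{Random Struct.\ Algor.}, 4(2), 1993.

\bibitem{Rei11} B.~W. Reichardt. Reflections for quantum query algorithms. In \emph{Proc.\ 22nd SODA}, 2011.

\bibitem{She22} A.~A. Sherstov. The approximate degree of DNF and CNF formulas. In \emph{Proc.\ 54th STOC}, 2022.

\bibitem{SS06} R.~\v{S}palek and M.~Szegedy. All quantum adversary methods are equivalent. \emph{Theory of Computing}, 2(1), 2006.

\bibitem{Spi71} P.~M. Spira. On time-hardware complexity tradeoffs for Boolean functions. In \emph{Proc.\ 4th Hawaii Internat.\ Symp.\ on System Sciences}, 1971.

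\bibitem{Sub61} B.~A. Subbotovskaya. Realizations of linear functions by formulas using $\vee$, $\&$, $^-$. \emph{Soviet Math.\ Doklady}, 2, 1961.

\bibitem{Tal14} A.~Tal. Shrinkage of De~Morgan formulae by spectral techniques. In \emph{Proc.\ 55th FOCS}, 2014.

\bibitem{Tal17} A.~Tal. Formula lower bounds via the quantum method. In \emph{Proc.\ 49th STOC}, 2017. See also ECCC TR16-179.

\bibitem{Vad12} S.~P. Vadhan. Pseudorandomness. \emph{Found.\ Trends Theor.\ Comput.\ Sci.}, 7(1--3), 2012.

\bibitem{Val84} L.~G. Valiant. Short monotone formulae for the majority function. \emph{J.\ Algorithms}, 5(3), 1984.

\end{thebibliography}

\end{document}
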